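\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1.25in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Area}{Area}

\title{Optimal Hessian Exponents for Bellman Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the best H\"older exponent of the Hessian for constant-coefficient Bellman equations, as a function of the ellipticity ratio $K$. First, for two operators in $\R^n$ we determine it up to dimensional constants. It has order $1$ for $n=3$, order $1/\log K$ for $n=4,5$, and the order of an explicit power of $K$ for $n\geq6$. Second, for arbitrary convex equations in $\R^2$ we determine it exactly, for every $K$.

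In particular, four is the least dimension in which two operators can produce arbitrarily small exponents, and solutions of convex uniformly elliptic equations in the plane are $C^{2,\alpha}$ for all $\alpha<0.8823\ldots$, whatever the ellipticity. This number is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The optimal exponent problem}

Let $F$ be a convex function of symmetric $n\times n$ matrices with $\lambda\tr N\leq F(M+N)-F(M)\leq\Lambda\tr N$ for $N\geq0$, and call $K=\Lambda/\lambda$ its ellipticity ratio. By the theorem of Evans and Krylov \cite{Ev,Kr,CC}, viscosity solutions of
\begin{equation}\label{eq:F}
F(D^2u)=0\qquad\text{in }B_1\subset\R^n
\end{equation}
satisfy interior $C^{2,\alpha_0}$ estimates for some $\alpha_0=\alpha_0(n,K)>0$. We ask how large this exponent can be. The model case is that of \emph{Bellman operators}
\[F(M)=\max_{A\in\mathcal A}\tr(AM),\qquad \mathcal A\subset\{\lambda\Id\leq A\leq\Lambda\Id\}\ \text{compact},\]
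which are exactly the positively $1$-homogeneous operators in this class. The simplest nonlinear example, which goes back to Br\'ezis and Evans \cite{BE}, is
\begin{equation}\label{eq:two}
\max\bigl\{\tr(A_+D^2u),\tr(A_-D^2u)\bigr\}=0,\qquad \Id\leq A_\pm\leq K\,\Id.
\end{equation}

Solutions of \eqref{eq:two} in $\R^2$ are $C^{2,1}$, by a theorem of Caffarelli, De Silva, and Savin \cite{CDS}. Fern\'andez-Real \cite{FR} recently showed that this fails in higher dimensions, and also for more operators. His main theorem provides, for each $\sigma\in(0,1)$ and a suitable $K$, a $(2+\sigma)$-homogeneous solution of \eqref{eq:two} in $\R^4$. His second theorem provides a planar solution with three operators, $K=3$, and homogeneity $2+\arctan2/\arctan3$. That paper leaves open the case of two operators in $\R^3$, the optimal exponents, and the set of subcubic homogeneities that occur in the plane.

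In the positive direction, quantitative bounds for $\alpha_0$ are given by Kim and Lee \cite{KL}. In the plane, Nirenberg's theorem \cite{Ni} makes convexity unnecessary, and Goffi \cite{Go} obtained explicit exponents depending on $K$; see also \cite{BK,HoZ} for linear nondivergence equations. Sharp exponents are known for some neighboring planar problems: divergence form equations \cite{PS}, the $p$-Laplacian \cite{IM}, and autonomous Beltrami equations \cite{HuZ}. For \eqref{eq:F} and \eqref{eq:two}, we know of no earlier regularity result that matches an example with exponent below one. We prove two such results here.

\subsection{Main results}

Let $\alpha_n(K)$ be the supremum of those $\alpha\in(0,1)$ for which all solutions in $B_1\subset\R^n$ of all equations \eqref{eq:two} belong to $C^{2,\alpha}_{\rm loc}$. Set
\[
\delta_n(K):=\begin{cases}1,&n=3,\\ 1/\log K,&n=4,5,\\ K^{-e_n},&n\geq6,\end{cases}
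\qquad\text{where}\quad e_n:=\frac1{n-4}\Bigl\lfloor\frac{(n-4)^2}4\Bigr\rfloor .
\]

\begin{thm}\label{thm:main}
For every $n\geq3$ there are constants $c_n,C_n>0$ such that
\[c_n\,\delta_n(K)\leq\alpha_n(K)\leq C_n\,\delta_n(K)\qquad\text{for all }K\geq2.\]
For $n\geq4$ and large $K$, the upper bound is realized by a homogeneous solution.
\end{thm}

Thus all solutions of \eqref{eq:two} in $\R^3$ are $C^{2,\alpha}$ for an absolute constant $\alpha>0$, and the dimension in \cite[Theorem~1.1]{FR} cannot be lowered. Reaching a small exponent $\sigma$ requires an ellipticity ratio exponential in $1/\sigma$ in dimensions four and five. From dimension six on, a polynomial ratio suffices.

\medskip

In the plane we find the exact exponent, with no restriction on the number of operators. For $\kappa\geq1$ let
\[s(\kappa):=\arctan\Bigl(\frac{\sqrt3\,(\kappa+1)}{2\sqrt\kappa}\Bigr)\Big/\arctan\sqrt{3\kappa}.\]
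We have $s(1)=s(\infty)=1$, and differentiation shows that $s'(\kappa)$ has the sign of $\frac{2(\kappa-1)}{\kappa+3}-s(\kappa)$. Since the fraction increases from $0$ to $2$, the function $s$ decreases up to a point $K_\sharp$ and increases afterwards. We define
\[\sigma(K):=s\bigl(\min\{K,K_\sharp\}\bigr),\qquad K_\sharp\approx4.158,\qquad \sigma_\sharp:=s(K_\sharp)=0.8823\ldots\]

\begin{thm}\label{thm:plane}
Let $n=2$ and $K>1$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $F$ is convex with ellipticity ratio $K$ and $F(0)=0$, then solutions of \eqref{eq:F} satisfy
\[\|u\|_{C^{2,\alpha}(B_{1/2})}\leq C(K,\alpha)\|u\|_{L^\infty(B_1)}\qquad\text{for every }0<\alpha<\sigma(K).\]
\item If moreover $F$ is a Bellman operator, then $u\in C^{2,\sigma(K)}_{\rm loc}(B_1)$.
\item For every $\sigma\in[\sigma(K),1)$, some Bellman equation with three matrices $\Id\leq A_j\leq K\,\Id$ has a nonzero $(2+\sigma)$-homogeneous solution in $\R^2$.
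\end{enumerate}
\end{thm}

So $\sigma(K)$ is the optimal Evans--Krylov exponent in the plane, and it never drops below $\sigma_\sharp$. The homogeneities in $(2,3)$ that occur for convex planar equations form exactly the interval $[2+\sigma_\sharp,3)$. Since $\sigma(3)=\arctan2/\arctan3$, the example of \cite[Theorem~1.2]{FR} is extremal for $K=3$, while every $K>3$ allows less regular solutions.

Two endpoint questions are not settled here. We do not decide whether solutions of \eqref{eq:two} in $\R^3$ are $C^{2,1}$, and we prove (ii) only for homogeneous $F$.

\subsection{The transmission and hodograph viewpoints}

Write $L_\pm=\tr(A_\pm D^2\,\cdot\,)$. If $u$ solves \eqref{eq:two}, the positive and negative parts of $q:=(L_+-L_-)u$ are $q^\pm=-L_\mp u$. Hence
\begin{equation}\label{eq:trans}
L_+q^+=L_-q^-\qquad\text{in the sense of distributions},
\end{equation}
as observed in \cite{AM,CDS}. The functions $q^\pm$ are then subsolutions of two different operators, with disjoint positivity sets. Soave and Terracini \cite{ST} estimate such pairs by a monotonicity formula of Alt--Caffarelli--Friedman type, whose exponent depends on the matrices through a partition problem. We also estimate a product of the two phases, but we measure each phase on its own ellipsoids.

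In the plane, the Hessian of a solution is a quasiregular map into the surface $\{F=0\}$, and its inverse solves a \emph{linear} system. For a Bellman operator the surface is a cone, and variables separate. This is the strategy used by Iwaniec and Manfredi \cite{IM} for $p$-harmonic functions. The new difficulty is that the resulting eigenvalue must be optimized over all convex cones.

\subsection{Ideas of the proofs}

For Theorem~\ref{thm:main}, we intersect a cube adapted to $L_+$ with a cube adapted to $L_-$. One of $q^\pm$ vanishes on half of the resulting box, and so it decays by an amount comparable to the capacity of the box. In $\R^3$ the relative size of the cubes can be chosen so that each operator sees only one thin direction, and then the capacity is bounded below. In higher dimensions the best choice gives $\delta_n(K)$. The matching examples come from running the construction of \cite{FR} on $\R^a\times\R^b$.

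For Theorem~\ref{thm:plane}, we view $\mathcal A$ as a convex set in the hyperbolic plane. Among the sets that allow a given homogeneity, we take one of least circumradius. Variations of its boundary show that it is a triangle, and a trace inequality shows that equilateral triangles are the best ones. This yields a Liouville theorem, and the estimates follow by a blow-up argument in the style of \cite{Si,Se}.

Section~\ref{sec:two} proves Theorem~\ref{thm:main}, and Section~\ref{sec:plane} proves Theorem~\ref{thm:plane}. The two sections are independent.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:two}

In this section $n\geq3$, and $c,C$ depend only on $n$ unless we say otherwise.

\subsection{A growth lemma for thin boxes}

For $0<t\leq1$ put
\[\cp_j(t):=1\quad(j=0,1),\qquad \cp_2(t):=\frac1{1+\log(1/t)},\qquad \cp_j(t):=t^{j-2}\quad(j\geq3).\]
The following is a case of the classical capacitary growth lemma; see \cite{La}.

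\begin{lem}\label{lem:growth}
Let $Q=\prod_i[-t_i,t_i]$, where $t\leq t_i\leq1$ and exactly $j$ of the $t_i$ are less than $1$. Let $v\geq0$ be continuous and subharmonic in $\overline B_{2\sqrt n}$, and suppose that $Z:=\{v=0\}\cap Q$ has measure at least $|Q|/2$. Then
\[\sup_{B_{\sqrt n}}v\leq\bigl(1-c\cp_j(t)\bigr)\sup_{B_{2\sqrt n}}v.\]
\end{lem}

\begin{proof}
Let $U$ be the Green potential in $B_{2\sqrt n}$ of the density $|Q|^{-1}\chi_Z$. Then $U\geq c$ in $B_{\sqrt n}$. Let $Q'=[-t,t]^j\times[-1,1]^{n-j}$. Since $|y|^{2-n}$ is symmetric decreasing in each variable,
\[\sup U\leq\frac C{|Q|}\int_Q|y|^{2-n}\,dy\leq\frac C{|Q'|}\int_{Q'}|y|^{2-n}\,dy\leq\frac C{\cp_j(t)}.\]
For the last step, write $y=(y',y'')\in\R^j\times\R^{n-j}$. The integral in $y''$ is at most $C$ if $j\leq1$, at most $C(1+|\log|y'||)$ if $j=2$, and at most $C|y'|^{2-j}$ if $j\geq3$.

The maximum principle in $B_{2\sqrt n}\setminus Z$ gives $v\leq(1-U/\sup U)\sup v$, and the claim follows.
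\end{proof}

\subsection{A box adapted to both operators}

\begin{lem}\label{lem:box}
Let $\Id\leq A_\pm\leq K\,\Id$ with $K\geq2$. There are a set $Q$ and invertible matrices $\Phi_\pm$, with $\Phi_\pm\Phi_\pm^T$ proportional to $A_\pm$, such that both $\Phi_\pm^{-1}Q$ are boxes as in Lemma~\ref{lem:growth} with $\cp_j(t)\geq c\,\delta_n(K)$.
\end{lem}

\begin{proof}
By simultaneous diagonalization, $A_+=\Phi_+\Phi_+^T$ and $A_-=\Phi_+\diag(K^{2\tau_i-1})\Phi_+^T$, with $\tau_i\in[0,1]$. Given $\tau\in[0,1]$, set
\[\Phi_-:=\Phi_+\diag(K^{\tau_i-\tau}),\qquad Q:=\Phi_+[-1,1]^n\cap\Phi_-[-1,1]^n.\]
Then $\Phi_\pm^{-1}Q$ are boxes with parameters
\[j_+=\#\{i:\tau_i<\tau\},\quad t_+=K^{-\tau},\qquad j_-=\#\{i:\tau_i>\tau\},\quad t_-=K^{\tau-1}.\]
If $n=3$, we let $\tau$ be the median of the $\tau_i$, so that $j_\pm\leq1$.

If $n\geq4$, put $m=n-4$ and take the largest $\tau\in[0,1]$ with $j_+\leq2+m(1-\tau)$. It exists because $\tau=0$ qualifies and $j_+$ is lower semicontinuous in $\tau$. Then $j_-\leq2+m\tau$. This is clear if $\tau=1$, and otherwise maximality gives $n-j_-\geq2+m(1-\tau)$.

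If $j_+\leq2$, then $\cp_{j_+}(t_+)\geq(1+\log K)^{-1}\geq c\,\delta_n(K)$. If $k:=j_+-2\geq1$, then $\tau>0$ and $k\leq m(1-\tau)$. This forces $m\geq2$ and $k\tau\leq k(m-k)/m\leq e_n$, so $\cp_{j_+}(t_+)=K^{-k\tau}\geq\delta_n(K)$. The other box is treated in the same way.
\end{proof}

\subsection{Homogeneous solutions}

We use the lifting lemma of Fern\'andez-Real.

\begin{lem}[{\cite[Lemma~2.1]{FR}}]\label{lem:lift}
Let $\sigma\in(0,1)$, and let $U_\pm\in C^\sigma_{\rm loc}(\R^n)$ be $\sigma$-homogeneous with $L_+U_+=L_-U_-$ as distributions. Then some $(2+\sigma)$-homogeneous $v\in C^{2,\sigma}_{\rm loc}(\R^n)$ satisfies $L_-v=U_+$ and $L_+v=U_-$.
\end{lem}

\begin{prop}\label{prop:examples}
Let $n\geq4$ and let $\sigma>0$ be small, depending on $n$. There is $K_\sigma\geq2$ with $\sigma\leq C\delta_n(K_\sigma)$ such that some equation \eqref{eq:two} with $K=K_\sigma$ has a nonzero $(2+\sigma)$-homogeneous solution.
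\end{prop}

\begin{proof}
Write points as $(x,y)\in\R^a\times\R^b$, with $a=\lfloor n/2\rfloor$ and $b=n-a$. For $0<\kappa\leq1/4$, the first Dirichlet eigenvalue of $\{|x|>\kappa|y|\}\cap\Sph^{n-1}$ is positive, continuous in $\kappa$, and at most $C\cp_a(\kappa)$. The bound follows from the test functions
\[\frac{\log^+(|x|/\kappa)}{\log(1/\kappa)}\quad\text{if }a=2,\qquad \min\bigl\{1,(|x|/\kappa-1)^+\bigr\}\quad\text{if }a\geq3.\]
Hence the eigenvalue equals $\sigma(\sigma+n-2)$ for some $\kappa_+\leq1/4$, and $\cp_a(\kappa_+)\geq c\sigma$. The eigenfunction gives a $\sigma$-homogeneous, $O(a)\times O(b)$-invariant function $W_+\in C^\sigma_{\rm loc}(\R^n)$ that is positive and harmonic in $\{|x|>\kappa_+|y|\}$ and zero elsewhere. In the same way we obtain $W_-$ in $\{|y|>\kappa_-|x|\}$, with $\cp_b(\kappa_-)\geq c\sigma$.

Let $K_\sigma:=(\kappa_+\kappa_-)^{-1}$. Then $K_\sigma\leq e^{C/\sigma}$. For $n\geq6$ we also have $K_\sigma\leq(C/\sigma)^{1/e_n}$, because $\frac1{a-2}+\frac1{b-2}=\frac1{e_n}$. Thus $\sigma\leq C\delta_n(K_\sigma)$. Define
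\begin{align*}
A_+&:=\diag(K_\sigma\Id_a,\Id_b),& U_+(x,y)&:=W_+(x/\sqrt{K_\sigma},y),\\
A_-&:=\diag(\Id_a,K_\sigma\Id_b),& U_-(x,y)&:=W_-(x,y/\sqrt{K_\sigma}).
\end{align*}
The sets $\{U_\pm>0\}$ are the two sides of $\Gamma=\{\kappa_-|x|^2=\kappa_+|y|^2\}$, and $L_\pm U_\pm=0$ off $\Gamma$. So $L_\pm U_\pm$ are nonzero positive measures on $\Gamma$. Both are $O(a)\times O(b)$-invariant and homogeneous of degree $\sigma-2$; in particular they do not charge the origin. These symmetries and the dilations act transitively on $\Gamma\setminus\{0\}$, so the two measures are proportional. After multiplying $U_-$ by a positive constant, Lemma~\ref{lem:lift} applies, and $u=-v$ solves \eqref{eq:two}.
\end{proof}

\subsection{Proof of the two-operator result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is trivial if $n=3$ or if $K$ is bounded. Otherwise apply Proposition~\ref{prop:examples} with $\sigma=C\delta_n(K)$, where $C$ is the constant in its statement. Since $\delta_n$ is decreasing, $K_\sigma\leq K$, and hence $\alpha_n(K)\leq\sigma$.

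For the lower bound, let $u$ solve \eqref{eq:two} and let $q$ be as in \eqref{eq:trans}. It is continuous by Evans--Krylov, and $L_\pm q^\pm=0$ in $\{q^\pm>0\}$. So $q^\pm$ is a nonnegative subsolution of $L_\pm$, and $q^\pm\in W^{1,2}_{\rm loc}$. Fix $z$ in a compact subset of $B_1$, and for small $r$ let $M_\pm(r)$ be the supremum of $q^\pm$ over $z+r\Phi_\pm B_{\sqrt n}$. One of $q^\pm$ vanishes on at least half of $z+rQ$. By Lemmas~\ref{lem:growth} and~\ref{lem:box},
\[M_+(r)M_-(r)\leq\bigl(1-c\,\delta_n(K)\bigr)M_+(2r)M_-(2r).\]
Iterating, we obtain
\begin{equation}\label{eq:product}
\sup_{B_r(z)}q^+\,\sup_{B_r(z)}q^-\leq C'r^{2\alpha},\qquad\alpha:=c_n\delta_n(K)<1.
\end{equation}
Here and below $C'$ may depend on $K$, $u$, and the compact set.

By \eqref{eq:trans}, $\diver(A\nabla q)=0$, where $A=A_+$ on $\{q>0\}$ and $A=A_-$ elsewhere. Suppose that $q(z)=0$. Moser's Harnack inequality, applied to $\sup_{B_{2r}(z)}q^\pm\mp q$, gives $\sup_{B_r(z)}q^\mp\leq C'\sup_{B_{2r}(z)}q^\pm$. Together with \eqref{eq:product}, this yields $\sup_{B_r(z)}|q|\leq C'r^\alpha$. Interior gradient estimates in each phase now give $q\in C^\alpha_{\rm loc}$. Since $L_+u=-q^-$, Schauder theory shows that $u\in C^{2,\alpha}_{\rm loc}$.
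\end{proof}

\section{Proof of Theorem~\ref{thm:plane}}\label{sec:plane}

\subsection{The cone of Hessians}\label{subsec:cone}

Put $\nu(t)=(\cos t,\sin t)$ and
\[J:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad E(t):=\begin{pmatrix}\cos t&-\sin t\\-\sin t&-\cos t\end{pmatrix},\qquad\xi\wedge\eta:=J\xi\cdot\eta.\]
Then $E^2=\Id$ and $\partial_tE=EJ=-JE$.

Every positive definite matrix is a multiple of exactly one matrix $\Id+p_1E(0)+p_2E(\pi/2)$ with $|p|<1$. We regard the disc $\{|p|<1\}$ as the Klein model of the hyperbolic plane, in which hyperbolic and Euclidean convexity agree. The group $SL_2(\R)$ acts transitively by isometries through $A\mapsto gAg^T$. Two matrices of determinant one are at distance $\ell$ with $\cosh\ell=\frac12\tr(AB^{-1})$. Discs, areas, and angles of subsets of the model are always hyperbolic.

Let $F$ be a Bellman operator with ellipticity ratio $K$. We may take $\mathcal A$ convex. Its image in the model is a compact convex set $P$, contained in the disc of radius $\frac12\log K$ about $0$. Every compact convex $P$ arises from some Bellman operator. If $G(t):=\max_{p\in P}p\cdot\nu(t)$ is the support function of $P$, then $\{F=0\}$ is the cone over the closed curve
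\[m:=\frac{E(t)-G(t)\Id}{\sqrt{1-G(t)^2}},\qquad\det m=-1.\]
For a.e.\ $t$ the maximum defining $G$ is attained at a single point $p$, and $|p|^2=G^2+G_t^2$. We denote by $A$ the matrix of determinant one representing this point, so that $\tr(Am)=0$. We parametrize the curve by its arclength $\theta$ for the Lorentzian quadratic form $-\det$, that is,
\begin{equation}\label{eq:theta}
d\theta=\frac{\sqrt{1-G^2-G_t^2}}{1-G^2}\,dt.
\end{equation}
Primes denote derivatives in $\theta$, and $T$ is the period in $\theta$.

Under $g\in SL_2(\R)$ the curve becomes $g^{-T}mg^{-1}$, and $d\theta$ is preserved. We may therefore check a covariant identity at a given $\theta$ by moving the support point to $0$, where $A=\Id$, $m=E$, and $m'=EJ$. In this way,
\begin{equation}\label{eq:frame}
m^{-1}m'=AJ,\qquad(AJ)^2=-\Id,\qquad m'm^{-1}m'=-m.
\end{equation}

A \emph{corner interval} is a maximal open interval of $\theta$ on which the support point is constant; that point is a \emph{corner} of $P$. Moving the corner to $0$, we see that the length of the interval is the exterior angle there, unless $P$ is a point. By Gauss--Bonnet for polygons, and by approximation in \eqref{eq:theta},
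\begin{equation}\label{eq:GB}
T=2\pi+\Area(P).
\end{equation}

For $\beta>0$ consider the linear system
\begin{equation}\label{eq:ode}
\xi'=\beta AJ\xi,\qquad\text{equivalently}\qquad m\xi'=\beta m'\xi,
\end{equation}
whose nonzero solutions turn counterclockwise. We call $P$ \emph{$\beta$-admissible} if some nonzero solution turns by at most $2\pi$ during one period. The final angle is an increasing function of the initial angle and commutes with translation by $2\pi$. So admissibility means that the mean turning per period is at most $2\pi$. It is thus independent of the starting point and invariant under $SL_2(\R)$. It is also preserved under Hausdorff limits, because the coefficients $m^{-1}\partial_tm$ then converge in $L^1$.

The next three subsections prove the following bound.

\begin{prop}\label{prop:beta}
Let $P$ be $\beta$-admissible and contained in a disc of radius $\frac12\log K$. Then $\beta\leq1/\sigma(K)$. If $P$ is a point or a segment, then $\beta\leq1$.
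\end{prop}

The last assertion is immediate. In that case a period consists of two intervals of length $\pi$ on which $A$ is constant, and for constant $A$ a solution makes half a turn in time $\pi/\beta$.

\subsection{A smallest admissible set}

Fix $\beta>1$ for which admissible sets exist, and put
\[\gamma:=1+2\beta>3.\]
By the circumradius of a set we mean the least radius of a closed disc containing it. By invariance and Blaschke's selection theorem, there is a $\beta$-admissible set $P$ of least circumradius $R$. It has nonempty interior. We keep this $P$ until the end of Section~\ref{subsec:triangle}.

\begin{lem}\label{lem:variation}
System \eqref{eq:ode} has a $T$-periodic solution $\xi$ that makes exactly one turn per period. Set
\[y:=\xi\cdot m\xi,\qquad w:=\frac{\tr A}{2\sqrt{1-G^2}}.\]
If $Q$ is a compact convex set with support function $G_Q$, and $P\cup Q$ lies in a disc of radius $R$, then
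\begin{equation}\label{eq:variation}
\int_0^Ty\,(G_Q-G)\,w\,d\theta\leq0.
\end{equation}
\end{lem}

\begin{proof}
A convex set in a disc of radius $R$ is a limit of sets of smaller circumradius, which are not admissible. So all its solutions turn by at least $2\pi$ in a period. For $P$, the least turning is therefore exactly $2\pi$. If $\xi_0$ is a minimizing initial vector and $\mathcal T\in SL_2(\R)$ is the monodromy, then $\mathcal T\xi_0$ is a positive multiple of $\xi_0$. The map induced by $\mathcal T$ on angles has derivative $|\xi_0|^2/|\mathcal T\xi_0|^2$, which equals $1$ at the minimum. Hence $\mathcal T\xi_0=\xi_0$.

Now deform $P$ to $(1-\eps)P+\eps Q$, which stays in the disc and has support function $G+\eps(G_Q-G)$. Keep $\xi_0$ fixed, use $t$ as the variable, and let a dot denote $\partial_\eps$ at $\eps=0$. The turning cannot decrease, so $\xi\wedge\dot\xi\geq0$ at the end of the period.

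The matrix $Z:=Jm$ is traceless with $Z^2=\Id$, so it anticommutes with its derivatives. The system reads $\xi_t=\beta Y\xi$ with $Y=ZZ_t$. For $X=Z\dot Z$ we have $\dot Y=X_t+[\dot Z,Z_t]$ and $[X,Y]=-[\dot Z,Z_t]$. Since $Y$ is traceless,
\[\partial_t(\xi\wedge\dot\xi)=\beta\,\xi\wedge\dot Y\xi,\qquad\partial_t(\xi\wedge X\xi)=\xi\wedge X_t\xi-\beta\,\xi\wedge[\dot Z,Z_t]\xi.\]
The function $\xi\wedge X\xi$ is periodic. Integrating over a period, we find
\[0\leq\beta(1+\beta)\int_0^{2\pi}\xi\wedge[\dot Z,Z_t]\xi\,dt.\]
Let $b:=-\frac12\tr(A\dot m)=(G_Q-G)w$. In coordinates where $A=\Id$ and $m=E$, we have $\dot m=aEJ-b\,\Id$ for some $a$, and so $[\dot Z,Z_t]=2b\,\theta_tEJ$. The integrand is therefore $-2b\,y\,\theta_t$, which proves \eqref{eq:variation}.
\end{proof}

We call the components of $\{y>0\}$ and $\{y<0\}$ \emph{positive} and \emph{negative arcs}.

\begin{lem}\label{lem:y}
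The following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item In each period $y$ has exactly six zeros, and it changes sign at each of them.
\item On corner intervals, $y''+\gamma^2y=0$. Positive arcs have length at most $\pi/\gamma$, and negative arcs have length at least $\pi/\gamma$.
\item Corner intervals have length less than $\pi/\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\vartheta=\arg\xi$, then $y$ has the sign of $\cos(t+2\vartheta)-G$. Since $G^2+G_t^2<1$, both functions $t+2\vartheta\pm\arccos G$ are strictly increasing. Each gains $6\pi$ per period, and they never lie in $2\pi\mathbb Z$ at the same time.

(b) Suppose first that $G$ is smooth near a given $\theta$. Then $m''+m$ is Lorentz-orthogonal to $m$ and $m'$, so it equals $-kA^{-1}$ for a scalar $k$. The function $\tr(A(\theta)m(\cdot))$ attains its maximum $0$ at $\theta$, and hence $k\geq0$. By \eqref{eq:frame} and \eqref{eq:ode},
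\[y'=\gamma\,\xi\cdot m'\xi,\qquad y''+\gamma^2y=-\gamma k\,\xi\cdot A^{-1}\xi\leq0.\]
On corner intervals $k=0$. This computation is valid for any solution of \eqref{eq:ode}, so by mollifying $G$ we get $y''+\gamma^2y\leq0$ as distributions in general. Sturm comparison gives the bounds on the arcs.

(c) Let $\sigma=1/\beta<1$. Define $M$ on $\R^2\setminus\{0\}$ by $M(r^\beta\xi(\theta))=r\,m(\theta)$. It is locally Lipschitz and $\sigma$-homogeneous, and \eqref{eq:ode} gives $(dM)x=\sigma M\,dx$. It follows that $M=D^2u$ for
\[u(x):=\frac{x\cdot M(x)x}{(1+\sigma)(2+\sigma)}.\]
Thus $u$ solves a convex uniformly elliptic equation away from the origin. For each unit vector $e$, the function $v=-u_{ee}$ is then a viscosity subsolution of Pucci's maximal operator there \cite[Section~6.1]{CC}. It is positive somewhere, since $e\cdot E(t)e=-1$ for some $t$.

Let $I$ be a corner interval, and move its corner to $0$. Then $m=E(t)$ on $\overline I$, and $|I|<\pi$. So we can choose $e$ with $v<0$ on the corresponding closed sector, whose opening is $\beta|I|$. If $\beta|I|\geq\pi$, there is a linear function $\ell\neq0$ with $v<0$ on $\{\ell\leq0\}\setminus\{0\}$. By homogeneity, a positive multiple of $\ell^\sigma$ touches $v$ from above in $\{\ell>0\}$. This is impossible, because $D^2(\ell^\sigma)$ is nonpositive and nonzero.
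\end{proof}

\begin{lem}\label{lem:corner}
Let $I=(\theta_0,\theta_1)$ be a corner interval, with corner $V$. Then
\begin{equation}\label{eq:corner}
\int_Iy\,\zeta\,d\theta\geq0
\end{equation}
for $\zeta_0=\sin(\theta-\theta_0)$, for $\zeta_1=\sin(\theta_1-\theta)$, and for $\min\{\zeta_0,\zeta_1\}$. If $V$ is interior to a disc of radius $R$ containing $P$, then equality holds for $\zeta_0$ and $\zeta_1$.
\end{lem}

\begin{proof}
Move $V$ to $0$, so that $w=1$ on $I$ and we may take $\theta=t$ there. For $\theta_*\in I$, cut off the corner by setting $Q_\eps=P\cap\{p\cdot\nu(\theta_*)\leq-\eps\}$. The removed part has diameter $O(\eps)$, and $P/\eps$ increases to the tangent cone at $V$. So $(G_{Q_\eps}-G)/\eps$ is bounded, tends to zero outside $\overline I$, and tends on $I$ to
\[-\min\bigl\{\zeta_0/\zeta_0(\theta_*),\ \zeta_1/\zeta_1(\theta_*)\bigr\}.\]
Apply \eqref{eq:variation}. Taking $\theta_*$ to be the midpoint, or letting it tend to an endpoint, gives \eqref{eq:corner}.

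In the last case we may also take for $Q_\eps$ the convex hull of $P$ and $\eps p$, where $p\cdot\nu=\zeta_i$ on $I$. The limit is then $\zeta_i\chi_I$, which gives the opposite inequality.
\end{proof}

\subsection{Reduction to triangles}

Let $\Sigma$ be the complement of the union of the corner intervals.

\begin{lem}\label{lem:negative}
Each negative arc contains exactly one point of $\Sigma$.
\end{lem}

\begin{proof}
Suppose that a negative arc contains two points of $\Sigma$. Corner intervals have $t$-length less than $\pi$, so we can find two such points in an open subinterval of the arc of $t$-length less than $\pi$. Choose support points for the two ends of this subinterval. The part of $\partial P$ between them is not contained in a line, for otherwise the subinterval would meet $\Sigma$ at most once. Replacing this part by its chord gives a set $Q\subsetneq P$ with $G_Q=G$ outside the subinterval. This contradicts \eqref{eq:variation}.

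Suppose next that a negative arc lies in a corner interval, which we write as $(-d,d)$. Up to a positive factor, $y=\cos(\gamma\theta+\eta)$ there. By Lemma~\ref{lem:y}(c), $d<\pi/2$ and $\gamma d<\pi+d$, so $\cos\gamma d<\cos d$. Now \eqref{eq:corner} gives
\[0\leq\int_{-d}^dy\sin(d-|\theta|)\,d\theta=2\cos\eta\;\frac{\cos d-\cos\gamma d}{\gamma^2-1}.\]
After reflecting $\theta$ if necessary, we may assume $0\leq\eta\leq\pi/2$. As the interval contains a whole negative arc, $\eta+\gamma d\geq3\pi/2$. Thus $\gamma d=\pi+\psi$ with $0\leq\pi/2-\eta\leq\psi<d$. Integration gives
\begin{equation}\label{eq:CD}
\frac{\gamma^2-1}{\sin2d}\int_{-d}^dy\sin(\theta+d)\,d\theta=C_1\cos\eta-C_2\sin\eta,
\end{equation}
where $C_1=\cos\psi\tan d-\gamma\sin\psi$ and $C_2=\gamma\cos\psi-\sin\psi\cot d>0$.

We claim that \eqref{eq:CD} is negative, contrary to \eqref{eq:corner}. This is clear if $C_1\leq0$. Otherwise it is at most
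\[C_1\sin\psi-C_2\cos\psi=\frac{\sin2\psi}{\sin2d}-\gamma.\]
If $d\leq\pi/4$, then $\sin2\psi<\sin2d$. If $d>\pi/4$, then $0<\pi-2\gamma d/3<\pi-2d<\pi/2$, and
\[\sin2\psi=\sin(3\pi-2\gamma d)\leq3\sin(\pi-2\gamma d/3)\leq3\sin2d.\]
Since $\gamma>3$, the claim follows.
\end{proof}

\begin{lem}\label{lem:third}
Suppose that a corner interval has one endpoint in a negative arc and the other in the closure of an adjacent positive arc. Let $a>0$ and $b\geq0$ be the lengths of its negative and positive parts. Then $2a<b$.
\end{lem}

\begin{proof}
After a translation and possibly a reflection, the interval is $(-a,b)$ and $y$ is a positive multiple of $\sin\gamma\theta$, with $a,b\leq\pi/\gamma$. By \eqref{eq:corner}, $\int_{-a}^b\sin\gamma\theta\,\sin(b-\theta)\,d\theta\geq0$; in particular $b>0$. Since $\gamma>3$, the quotient $\sin\frac{\gamma(b-\theta)}3\big/\sin(b-\theta)$ is positive and strictly increasing on $(-a,b)$. As $\sin\gamma\theta$ has the sign of $\theta$, we deduce
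\[0<\int_{-a}^b\sin\gamma\theta\,\sin\frac{\gamma(b-\theta)}3\,d\theta=\frac3{2\gamma}\,\sin^2\frac{\gamma(a+b)}3\,\sin\frac{\gamma(b-2a)}3.\]
The last argument lies in $(-\pi,\pi)$, so $b>2a$.
\end{proof}

\begin{prop}\label{prop:triangle}
The set $P$ is a triangle.
\end{prop}

\begin{proof}
Call a positive arc \emph{occupied} if its closure meets $\Sigma$. If no arc is occupied, then $\Sigma$ has three points per period by Lemmas~\ref{lem:y}(a) and~\ref{lem:negative}, and $P$ is a triangle.

Suppose that two of the three positive arcs are occupied. They are adjacent to a common negative arc. Apply Lemma~\ref{lem:third} on both sides of the point of $\Sigma$ in that arc. Each of its two parts has length less than $\pi/(2\gamma)$, contrary to Lemma~\ref{lem:y}(b).

Suppose finally that exactly one arc is occupied, and let $L$ be its length. Let $\theta_1<\theta_2<\theta_3<\theta_1+T$ be the points of $\Sigma$ in the negative arcs, with the occupied arc between $\theta_1$ and $\theta_2$. Lemma~\ref{lem:third} gives
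\[\theta_2-\theta_1<\frac32L\leq\frac{3\pi}{2\gamma}<\frac\pi2.\]
Both $(\theta_2,\theta_3)$ and $(\theta_3,\theta_1+T)$ are corner intervals; call their corners $V_1$ and $V_2$. Let $V$ be any point of $P$ off the segment $V_1V_2$. The triangle $V_1VV_2$ has area at most $\Area(P)$, and its exterior angles at $V_1,V_2$ are at least those of $P$. By \eqref{eq:GB}, its exterior angle at $V$ is at most $\theta_2-\theta_1$. So the angle at $V$ is obtuse, and it exceeds the sum of the other two angles. The median from $V$ is therefore shorter than half of $V_1V_2$. In other words, $V$ is interior to the disc with diameter $V_1V_2$.

This disc contains $P$ and has radius at most $R$. The equality case of Lemma~\ref{lem:corner} thus applies to the corner interval $I$ starting at $\theta_1$. It shows that $\int_Iy\sin(\theta-\theta_*)\,d\theta=0$ for every $\theta_*$. But $|I|<\pi$, and $y$ changes sign exactly once in $I$. Taking $\theta_*$ to be that zero gives a contradiction.
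\end{proof}

\subsection{The best triangle}\label{subsec:triangle}

Let $a_1,a_2,a_3$ be the interior angles of $P$, let $\ell_1,\ell_2,\ell_3$ be the opposite sides, and let $2S=\pi-\sum a_j$ be the area. By Lemma~\ref{lem:y}(c),
\[\varphi_j:=\pi-\beta(\pi-a_j)\in(0,a_j).\]
Let $A_j$ be the vertices, normalized by $\det A_j=1$. The monodromy of \eqref{eq:ode} is the product of the three matrices $-\cos\varphi_j\,\Id+\sin\varphi_j\,A_jJ$, and its trace is $2$. Below, $\{i,j,k\}=\{1,2,3\}$. Moving one vertex to $0$, we find
\[\tr(A_iJA_jJ)=-2\cosh\ell_k,\qquad|\tr(A_1JA_2JA_3J)|=2\Delta,\]
where $\Delta:=\sinh\ell_1\sinh\ell_2\sin a_3$. Expanding the trace of the monodromy gives
\begin{equation}\label{eq:trace}
1\leq-\prod_j\cos\varphi_j+\sum_k\cos\varphi_k\sin\varphi_i\sin\varphi_j\cosh\ell_k+\Delta\prod_j\sin\varphi_j.
\end{equation}

\begin{lem}\label{lem:equilateral}
Inequality \eqref{eq:trace} remains true, with the same $\beta$, for the equilateral triangle of area $2S$.
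\end{lem}

\begin{proof}
Set $c_j=\sin(a_j+S)$ and $r_j=\sin\varphi_j/\sin a_j$. The hyperbolic law of cosines for angles gives
\begin{equation}\label{eq:cosines}
\cosh\ell_k-1=\frac{2c_k\sin S}{\sin a_i\sin a_j},\qquad\cosh\ell_k+1=\frac{2c_ic_j}{\sin a_i\sin a_j}.
\end{equation}
Hence the right side of \eqref{eq:trace} equals $-\cos(\varphi_1+\varphi_2+\varphi_3)+2W\sin S$, where
\[W:=r_1r_2c_3\,(\cos\varphi_3+2r_3c_1c_2)+r_3H,\qquad H:=r_1c_2\cos\varphi_2+r_2c_1\cos\varphi_1.\]
The quantity $W$ is symmetric in the three angles. Label them so that $a_1\geq a_3\geq a_2$; then $\cos\varphi_3>0$. We show that $W$ does not decrease when $a_1$ and $a_2$ are replaced by their mean $a$. This operation preserves $S$, $\sum\varphi_j$, and the positivity of the $\varphi_j$. Repeating it leads to equal angles in the limit.

Write $a_{1,2}=a\pm d$ and $\varphi_{1,2}=\varphi\pm\beta d$. We may assume $d>0$, and then
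\[0<d<\beta d<\varphi<a<\pi/2.\]
It follows that
\[r_1r_2=\frac{\sin^2\varphi-\sin^2\beta d}{\sin^2a-\sin^2d}\leq\frac{\sin^2\varphi}{\sin^2a},\qquad c_1c_2\leq\sin^2(a+S).\]
The value of $H$ at $d=0$ is $H_0=\sin2\varphi\,\sin(a+S)/\sin a$, and the addition formulas give
\[(H-H_0)\sin a_1\sin a_2=\sin(2a+S)\,\sin^2d\,\bigl(\sin2\varphi\cot a-\sin2\beta d\,\cot d\bigr).\]
This is nonpositive, because $2a+S<\pi$ and
\[\sin2\varphi\cot a\leq2\cos^2\varphi\leq2\cos^2\beta d\leq\sin2\beta d\,\cot d.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:beta}]
We may assume $\beta>1$, and replace $P$ by the smallest admissible set considered above. It is a triangle contained in a disc of radius $\frac12\log K$. Let $\frac12\log\kappa$ be the circumradius of the equilateral triangle with the same area.

We first note that $\kappa\leq K$. Indeed, $P$ lies in a triangle inscribed in the circle of radius $\rho=\frac12\log K$. An inscribed triangle satisfies $\tanh(\ell_k/2)=c_k\tanh\rho$, so \eqref{eq:cosines} and the concavity of $\log\sin$ give, for its half-area $S$,
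\[\sin S=c_1c_2c_3\tanh^2\rho\leq\sin^3\frac{\pi+S}3\,\tanh^2\rho,\]
with equality in the equilateral case. Thus the equilateral triangle with that area has circumradius at most $\rho$, and so does any smaller equilateral triangle.

Let $C=\frac{\kappa+1}{2\sqrt\kappa}=\cosh(\frac12\log\kappa)$. Our equilateral triangle satisfies
\[\cosh\ell=\frac{3C^2-1}2,\qquad\Delta=\frac{3\sqrt3}2\,C(C^2-1),\qquad\pi-a=2\arctan(\sqrt3\,C).\]
With $f(\varphi):=\frac12(\cos\varphi+\sqrt3\,C\sin\varphi)>0$, Lemma~\ref{lem:equilateral} becomes $1\leq4f^3-3f$. This says $(f-1)(2f+1)^2\geq0$, so $f(\varphi)\geq1$.

The function $f$ is strictly increasing on $[0,\pi/3]$. This interval contains $\varphi$ and $\varphi_0:=\pi-2\arctan\sqrt{3\kappa}$, and $f(\varphi_0)=1$. Hence $\varphi\geq\varphi_0$, that is, $\beta(\pi-a)\leq2\arctan\sqrt{3\kappa}$. We conclude that $1/\beta\geq s(\kappa)\geq\sigma(K)$.
\end{proof}

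\subsection{The hodograph transform}

We now return to general sets $P$ and relate admissibility to arbitrary solutions.

\begin{lem}\label{lem:hodograph}
Let $F$ be a Bellman operator with associated set $P$, and let $F(D^2u)=0$. Assume one of the following:
\begin{enumerate}[label={\rm(\alph*)}]
\item $u$ is defined in $\R^2$, and $D^2u$ is nonconstant with polynomial growth;
\item $u$ is defined near $0$, $D^2u(0)=0$, and $D^2u\not\equiv0$ in every neighborhood of $0$.
\end{enumerate}
Then $P$ is $\beta$-admissible for some $\beta>0$ such that $|D^2u(x)|$ is comparable to $|x|^{1/\beta}$, as $|x|\to\infty$ in case {\rm(a)} and as $x\to0$ in case {\rm(b)}.
\end{lem}

\begin{proof}
Difference quotients $v$ of $u$ solve linear uniformly elliptic equations, so $|D^2v|^2\leq-C\det D^2v$. Integration by parts against a cutoff gives $u\in W^{3,2}_{\rm loc}$; cf.\ \cite{Ni}.

Let $z=x_1+ix_2$ and $h=2u_{zz}$. If $D^2u=r(E(t)-G(t)\Id)$, then $h=re^{it}$. Extend $G$ to the plane by $1$-homogeneity; its Lipschitz constant is some $k<1$. The equation reads $\Delta u=-2G(h)$, and so
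\[|h_{\bar z}|=|\partial_z(G\circ h)|\leq\tfrac k2\bigl(|h_z|+|h_{\bar z}|\bigr).\]
Thus $h$ is quasiregular. By the Stoilow factorization \cite[Section~5.5]{AIM}, $h=f\circ\chi$, with $\chi$ a quasiconformal homeomorphism of the plane and $f$ holomorphic. The maps $\chi^{\pm1}$ have polynomial growth, so in case (a) $f$ is a nonconstant polynomial. In both cases $h=\zeta^N$ for some $N\geq1$, where $\zeta$ is a quasiconformal coordinate near $\infty$ or near $0$, respectively.

Inverting $\zeta$, we parametrize a punctured neighborhood of that point by a $W^{1,2}_{\rm loc}$ homeomorphism $x(\tau,\theta)$, with $\tau$ in a half-line and $\theta\in\R/NT\mathbb Z$, such that
\[D^2u(x(\tau,\theta))=e^\tau m(\theta).\]
Quasiconformal maps are differentiable a.e.\ and preserve null sets, so the chain rule applies. By the symmetry of third derivatives, $e^\tau mx_\theta=D^3u[x_\tau,x_\theta]=e^\tau m'x_\tau$. In view of \eqref{eq:frame},
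\[x_\tau=\mathcal Dx,\qquad\mathcal D:=-AJ\partial_\theta.\]
The operator $\mathcal D$, with domain the $NT$-periodic $W^{1,2}$ functions, is self-adjoint for the product $\int\xi\cdot A^{-1}\eta\,d\theta$ and has compact resolvent. Projecting on its eigenspaces, we get
\[x(\tau,\cdot)=\sum_je^{\beta_j\tau}\xi_j,\qquad\mathcal D\xi_j=\beta_j\xi_j,\]
where the $\beta_j$ are distinct and we keep only nonzero terms.

In case (a), $|x|\leq Ce^{C\tau}$, so there is a largest $\beta_j$. In case (b), $x$ is bounded as $\tau\to-\infty$, so there is a smallest one. Call it $\beta$, and let $\xi$ be its coefficient. Then $e^{-\beta\tau}x(\tau,\cdot)\to\xi$ in the graph norm of $\mathcal D$, hence uniformly. The function $\xi$ solves \eqref{eq:ode}, so it never vanishes. Therefore $|x|$ is comparable to $e^{\beta\tau}$, and $\beta>0$. Finally, $x(\tau,\cdot)$ is a Jordan curve around the origin for large $|\tau|$. So $\xi$ makes one turn in $N$ periods, and $P$ is $\beta$-admissible.
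\end{proof}

\begin{prop}\label{prop:liouville}
Let $F$ be convex with ellipticity ratio $K$ and $F(0)=0$. Let $F(D^2u)=0$ in $\R^2$, with $|D^2u(x)|\leq C(1+|x|)^\alpha$. If $0<\alpha<\sigma(K)$, then $D^2u$ is constant. If $F$ vanishes on a line through the origin, the same holds for $0<\alpha<1$.
\end{prop}

\begin{proof}
Let $\omega(r)=\sup_{B_r}|D^2u|$. If $\omega$ is bounded, the rescaled Evans--Krylov estimate shows that $D^2u$ is constant. Otherwise, fix $\alpha'>\alpha$ below the stated threshold. Since $r^{-\alpha'}\omega(r)\to0$, there are $r_k\to\infty$ with $\omega(r\,r_k)\leq r^{\alpha'}\omega(r_k)$ for all $r\geq1$.

Subtract the affine part of $u$ at $0$. By Evans--Krylov, a subsequence of $u(r_kx)/(r_k^2\omega(r_k))$ converges in $C^2_{\rm loc}$ to a function $v$ with
\[D^2v(0)=0,\qquad\sup_{B_1}|D^2v|=1,\qquad\sup_{B_r}|D^2v|\leq r^{\alpha'}\quad(r\geq1).\]
It solves the equation for the Bellman operator $F_\infty(M)=\lim_{r\to\infty}F(rM)/r$. Lemma~\ref{lem:hodograph}(a) shows that the associated set $P$ is $\beta$-admissible with $1/\beta\leq\alpha'$. If $F$ vanishes on $\R M_0$, then $\tr(AM_0)=0$ for all matrices $A$ of $F_\infty$, so $P$ is a point or a segment. In either case we contradict Proposition~\ref{prop:beta}.
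\end{proof}

\subsection{Proof of the planar result}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
(i) Normalize $\lambda=1$. Suppose the estimate fails along solutions $u_j$ of equations $F_j(D^2u_j)=0$, with $\|u_j\|_{L^\infty(B_1)}\leq1$. Define
\[\Theta(r):=\sup_j\ \sup_{z\in B_{1/2}}\ \sup_{r\leq\rho\leq1/4}\ \rho^{-\alpha}\sup_{B_\rho(z)}|D^2u_j-D^2u_j(z)|.\]
By Evans--Krylov, $\Theta(r)$ is finite for $r>0$, and by assumption it tends to infinity as $r\downarrow0$. Choose $j_k$, $z_k$, and $\rho_k\geq1/k$ for which the quantity above is at least $\frac12\Theta(1/k)$, hence at least $\frac12\Theta(\rho_k)$. Then $\rho_k\to0$.

Let $M_k=D^2u_{j_k}(z_k)$ and $\omega_k=\sup_{B_{\rho_k}(z_k)}|D^2u_{j_k}-M_k|$. Let $p_k$ be the second-order Taylor polynomial of $u_{j_k}$ at $z_k$, and set
\[v_k(x):=\frac{(u_{j_k}-p_k)(z_k+\rho_kx)}{\rho_k^2\,\omega_k},\qquad\widetilde F_k(M):=\frac{F_{j_k}(M_k+\omega_kM)}{\omega_k}.\]
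Then $\widetilde F_k(D^2v_k)=0$, $\widetilde F_k(0)=0$, and
\[D^2v_k(0)=0,\qquad\sup_{B_1}|D^2v_k|=1,\qquad\sup_{B_r}|D^2v_k|\leq2r^\alpha\quad\Bigl(1\leq r\leq\frac1{4\rho_k}\Bigr).\]
Along a subsequence, $\widetilde F_k$ converges locally uniformly to a convex $\widetilde F$ with the same ellipticity, and $v_k$ converges in $C^2_{\rm loc}(\R^2)$. The limit contradicts Proposition~\ref{prop:liouville}.

\smallskip
(ii) We first claim that if $F$ is a Bellman operator, $\|u\|_{L^\infty(B_1)}\leq1$, and $|D^2u|\geq c_0>0$ in $B_1$, then
\begin{equation}\label{eq:away}
\|u\|_{C^{2,\alpha}(B_{1/2})}\leq C(K,\alpha,c_0)\qquad\text{for every }\alpha<1.
\end{equation}
To see this, repeat the argument above. Now $\omega_k\to0$ by Evans--Krylov, and we may assume $M_k\to M_0\neq0$. By homogeneity, $\widetilde F_k(rM_k)=0$ for $|r|<1/\omega_k$. So $\widetilde F$ vanishes on $\R M_0$, and the second part of Proposition~\ref{prop:liouville} gives the contradiction.

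Since $\sigma(K)<1$, estimate \eqref{eq:away} settles the points where $D^2u\neq0$. Consider a zero of $D^2u$, say the origin, near which $D^2u\not\equiv0$. By Lemma~\ref{lem:hodograph}(b) and Proposition~\ref{prop:beta}, $|D^2u(x)|$ is comparable to $|x|^\sigma$ near $0$, for some $\sigma\geq\sigma(K)$. Subtract the affine part of $u$, and apply \eqref{eq:away} to $r^{-2-\sigma}u(rx)$ on small balls covering $B_2\setminus B_{1/2}$. For small $r$ this gives
\[[D^2u]_{C^{\sigma(K)}(B_{2r}\setminus B_{r/2})}\leq Cr^{\sigma-\sigma(K)}\leq C.\]
Together with $|D^2u(x)|\leq C|x|^{\sigma(K)}$, this shows that $u$ is $C^{2,\sigma(K)}$ near the origin.

\smallskip
(iii) We use the three-sector construction of \cite[Section~3]{FR}, which is the case $\kappa=3$ of what follows. Choose $\kappa\in(1,K]$ with $s(\kappa)=\sigma$. Let $A_0=\diag(\kappa,1)$, and let $A_1,A_2$ be its conjugates by the rotations through $\pm2\pi/3$. In the sector of opening $2\pi/3$ centered on the positive $x_1$-axis, set
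\[u:={\rm Re}\,(z^{2+\sigma}),\qquad z:=x_1/\sqrt\kappa+ix_2.\]
Then $\tr(A_0D^2u)=0$ and $|\arg z|\leq\vartheta:=\arctan\sqrt{3\kappa}$. The definition of $s$ gives
\[\tan(\sigma\vartheta)=\frac{\sqrt3\,(\kappa+1)}{2\sqrt\kappa},\qquad\text{and hence}\qquad\tan\bigl((1+\sigma)\vartheta\bigr)=-\sqrt{3/\kappa}.\]
The normal derivative of $u$ on the boundary rays is a multiple of
\[\sqrt{3/\kappa}\,\cos\bigl((1+\sigma)\vartheta\bigr)+\sin\bigl((1+\sigma)\vartheta\bigr)=0.\]
As $u$ is even in $x_2$, its extension by rotations through $2\pi/3$ is the even reflection across these rays. The extension has a $C^{2,1}$ angular profile, so it belongs to $C^{2,\sigma}_{\rm loc}(\R^2)$.

In the original sector, with $\psi=\sigma\arg z$, the traces $\tr(A_1D^2u)$ and $\tr(A_2D^2u)$ equal
\[(2+\sigma)(1+\sigma)|z|^\sigma\,\frac{\sqrt3\,(\kappa-1)}{2\sqrt\kappa}\,\bigl(\pm\sin\psi-\tan(\sigma\vartheta)\cos\psi\bigr).\]
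Both are nonpositive, since $|\psi|\leq\sigma\vartheta<\pi/2$. By rotational symmetry, $\max_j\tr(A_jD^2u)=0$ in all of $\R^2$.
\end{proof}

\end{document}
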